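\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\s}{\sigma}
\DeclareMathOperator{\Cab}{Cab}
\DeclareMathOperator{\sgn}{sgn}

\title{Functorial maps and minimal braid diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A word in the Artin generators of the braid group $B_n$ is minimal if no shorter word represents the same braid. J.~Stallings conjectured that a minimal word stays minimal when its last letter is repeated. We disprove this conjecture for all $n\ge 9$. We also prove that for $n\ge 40$ the minimal words of $B_n$ do not form a regular language.

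Both examples are cables of braids on five strands. The lower bounds for their lengths come from erasing strands and from the longitude of a chosen strand. The homotopy indices of the crossings where this strand passes over the others restrict the order in which crossings can occur in a short diagram.
\end{abstract}

\section{Introduction}

The word length in the Artin generators $\s_1,\dots,\s_{n-1}$ is the crossing number of a braid, and little is known about the words which realize it. M.~Paterson and A.~Razborov~\cite{PR} showed that recognizing minimal words is co-NP-complete when the number of strands is part of the input. Their theorem does not concern any fixed group $B_n$.

Two basic questions have been asked about minimal words. The first is the conjecture of J.~Stallings~\cite[Problem 1.84]{Kirby} that they are closed under \emph{end extension}: if $W\s_i^{\epsilon}$ is minimal, $\epsilon=\pm1$, then so is $W\s_i^{\epsilon}\s_i^{\epsilon}$. It holds in $B_3$, whose minimal words were described by M.~Berger~\cite{Berger} and L.~Sabalka~\cite{Sabalka}. It also holds for homogeneous words, which are minimal by a theorem of I.~Alekseev and G.~Mamedov~\cite{AM}.

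The second question is whether the minimal words of $B_n$ form a regular language, that is, whether a finite automaton recognizes them. The answer is positive for $B_3$~\cite{Sabalka}, for dihedral Artin groups~\cite{MM} and for Artin groups of large type~\cite{HR}. It is positive for all $n$ if the Artin generators are replaced with the Garside generators~\cite{CM}. Computer experiments on $B_4$ are reported in~\cite{Fromentin}. To our knowledge, neither question had been answered for any $n\ge4$.

Our aim is to give a negative answer to both questions: to the first for $n\ge9$ (Theorem~\ref{thm:stallings}) and to the second for $n\ge40$ (Theorem~\ref{thm:regular}).

We describe the method in the language of I.~Nikonov's paper~\cite{Nikonov}, which develops V.\,O.~Manturov's parity theory~\cite{Manturov}. A \emph{functorial map} replaces each crossing of a diagram with a tangle, chosen according to a label of the crossing, in a way that respects the moves. Among these maps are the \emph{order maps}, which switch some of the crossings. We take the longitude of one strand, whose factors record the homotopy classes of the crossings switched by the order map which pushes this strand under the others. If this strand is a thick cable, then a short diagram can afford only a few crossings with it. The homotopy class of a single such crossing is then an invariant, and it tells us what must have happened earlier in the diagram.

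Two identities in $B_3$ show where the examples come from.

\begin{example}[Together or in turn]\label{ex:turn}
Let $|i-j|=1$. The braid relation gives
\begin{equation}\label{eq:turn}
\s_i^2\s_j\s_i^2=(\s_i\s_j^2\s_i)\s_j=\s_j(\s_i\s_j^2\s_i).
\end{equation}
In $\s_i\s_j^2\s_i$ two strands go around a third one together. In $\s_i^2\s_j\s_i^2$ they go in turn, and this absorbs one crossing between them. In Section~\ref{sec:stallings} two strands make two such loops. It is cheap to make both loops together, and it is cheap to make both in turn, but every intermediate choice is expensive.
\end{example}

\begin{example}[Transfer of twists]\label{ex:transfer}
Let $U=\s_i\s_j^2\s_i$, $|i-j|=1$. The element $\s_j^2U$ is the full twist on three strands, so it commutes with $\s_i$ and $\s_j$. Hence
\begin{equation}\label{eq:transfer}
\s_j^{2b}\s_i^2\s_j^{-2b}=U^{-b}\s_i^2U^{b},\qquad b\in\mathbb Z.
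\end{equation}
Thus, opposite twists of two thick strands can be cancelled across a clasp with a thin strand, at the price of winding the thin strand around them. In Section~\ref{sec:regular} there are two clasps, and the transfer across one of them has an additional fixed cost. Whether this cost can be avoided depends on a comparison of two unbounded exponents.
\end{example}

In Section~\ref{sec:traits} we fix notation for braid diagrams and their crossings. Section~\ref{sec:maps} introduces the functorial maps and the invariant we use. The two theorems are proved in Section~\ref{sec:examples}, and Section~\ref{sec:open} lists what remains open. Appendix~\ref{app:three} gives an estimate for diagrams on three strands, and Appendix~\ref{app:table} tabulates the crossings of our examples.

\section{Crossing traits of braid diagrams}\label{sec:traits}

\subsection{Diagrams and the component index}

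A \emph{diagram} on $n$ strands is a word in the letters $\s_1^{\pm1},\dots,\s_{n-1}^{\pm1}$. Its letters are the \emph{crossings}, and the exponent of a letter is its \emph{sign}. In $\s_i$ the strand in position $i$ passes over the strand in position $i+1$, and in $\s_i^{-1}$ it passes under that strand. We think of a word as read in time, from its first letter to its last. At a given moment we write $p<q$ if the strand $p$ is to the left of the strand $q$. The length of a minimal diagram of a braid $\beta$ is denoted by $|\beta|$.

Following~\cite{Nikonov}, a \emph{trait} is a labelling of crossings which is preserved by the moves. The sign is a trait. So is the \emph{component index}, the ordered pair formed by the upper and the lower strand of a crossing.

\begin{definition}
For strands $p,q$ of a diagram $D$, let $c_{pq}$ be the number of crossings between them and $e_{pq}$ the sum of the signs of these crossings. The \emph{defect} of the pair is
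\[
d_{pq}=\tfrac12\left(c_{pq}-|e_{pq}|\right).
\]
\end{definition}

The number $e_{pq}$ depends only on the braid. The defect is a nonnegative integer, and it vanishes exactly when all crossings between $p$ and $q$ have the same sign.

\subsection{Labels of strands}

Let $F$ be the free group with a generator $m_p$ for each strand $p$, and write $a^b=b^{-1}ab$. At the beginning of a diagram give the strand $p$ the label $m_p$. At a crossing of sign $\epsilon$ the lower strand keeps its label $b$, and the label $a$ of the upper strand becomes $a^{b^\epsilon}$. Thus,
\[
\s_i\colon(a,b)\mapsto(b,a^b),\qquad \s_i^{-1}\colon(a,b)\mapsto(aba^{-1},a).
\]
This is Artin's action~\cite{Artin}. It satisfies the braid relations, so the final labels depend only on the braid.

Consider two adjacent strands with labels $(a,b)$. The word $\s_i^{2}$ conjugates both labels by $ab$. Hence, after $\s_i^j$ the strand which started on the right has the label
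\begin{equation}\label{eq:two}
b^{(ab)^{\lfloor j/2\rfloor}}.
\end{equation}
If $a$ and $b$ are distinct generators of $F$, this label determines $\lfloor j/2\rfloor$.

\section{Functorial maps of braids}\label{sec:maps}

\subsection{Erasing and cabling}

The first two maps depend only on the strands which meet at a crossing. \emph{Erasing} removes a set of strands together with their crossings. \emph{Cabling} with positive integer weights $w_p$ replaces each strand $p$ with $w_p$ parallel strands, and each crossing of $p$ and $q$ with a block of $w_pw_q$ crossings of the same sign. Both maps are well defined on braids. We denote the cabling by $\Cab$.

\begin{definition}
The \emph{weighted length} of a diagram $D$ is
\[
\|D\|=\sum_{\{p,q\}}w_pw_q\,c_{pq}=\sum_{\{p,q\}}w_pw_q\left(|e_{pq}|+2d_{pq}\right).
\]
The weighted length $\|\beta\|$ of a braid is the minimum of $\|D\|$ over its diagrams.
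\end{definition}

Simulating weights by parallel strands is a standard device, cf.~\cite{PR}. We need it in the following form.

\begin{proposition}\label{prop:cable}
For any braid $\beta$ and any weights, $|\Cab(\beta)|=\|\beta\|$.
\end{proposition}

\begin{proof}
The diagram $\Cab(D)$ has $\|D\|$ crossings, so $|\Cab(\beta)|\le\|\beta\|$.

Let $E$ be any diagram of $\Cab(\beta)$. Choose one strand in each cable, uniformly and independently, and erase the others. The result $D$ is a diagram of $\beta$. A crossing of $E$ between the cables $p\ne q$ survives with probability $1/(w_pw_q)$, and in that case it contributes $w_pw_q$ to $\|D\|$. Hence the mean value of $\|D\|$ is at most the length of $E$.
\end{proof}

\begin{remark}\label{rem:more}
A word which is minimal in $B_n$ is minimal in $B_{n'}$ for all $n'\ge n$. Indeed, erasing the additional strands does not increase the length of a diagram.
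\end{remark}

\subsection{The order map and the homotopy index}

Fix a strand $H$. Let $\tau_H$ be the trait equal to $1$ on the crossings where $H$ is the upper strand, and to $0$ on the others. It is an order in the sense of~\cite{Nikonov}. Its functorial map switches the crossings with $\tau_H=1$, and so pushes $H$ under the rest of the diagram. We measure what is lost in this operation.

\begin{definition}
Let $v$ be a crossing of $D$ with $\tau_H(v)=1$. Its \emph{homotopy index} $h(v)$ is the label which the lower strand of $v$ carries, at the moment of $v$, in the diagram obtained from $D$ by erasing $H$. The \emph{index word} of $D$ is
\[
I_H(D)=\prod_{v\colon\tau_H(v)=1}h(v)^{\sgn(v)},
\]
where the factors are taken in the order of time.
\end{definition}

\begin{proposition}\label{prop:index}
The element $I_H(D)$ depends only on the braid represented by $D$.
\end{proposition}

\begin{proof}
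In the diagram $D$ itself the final label of $H$ is $m_H^{\lambda}$, where $\lambda$ is the product of the labels of the lower strands at the crossings with $\tau_H=1$, raised to the signs of these crossings. The centralizer of $m_H$ in $F$ is $\langle m_H\rangle$. Hence the coset $\langle m_H\rangle\lambda$ depends only on the braid. Now put $m_H=1$. The labels of the other strands become their labels in the diagram with $H$ erased, and the coset becomes the element $I_H(D)$.
\end{proof}

The proof shows that $I_H$ is the classical longitude of the strand $H$ in the complement of the other strands. What matters for us is that each of its factors belongs to one crossing.

\begin{corollary}\label{cor:single}
Let two diagrams of the same braid each have exactly one crossing with $\tau_H=1$, and let these crossings be positive. Then their homotopy indices are equal.
\end{corollary}

\section{Examples of minimal diagrams}\label{sec:examples}

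\subsection{End extension}\label{sec:stallings}

Consider five strands, in the initial order
\[
z,\ H,\ x,\ y,\ K,\qquad\text{with the weights}\qquad 2,\ 4,\ 1,\ 1,\ 1.
\]
Let
\begin{align*}
u&=\s_1\cdot\s_2^2\cdot\s_4\s_3^2\s_4\cdot\s_2\s_3\cdot\s_1\s_2^2\s_1\cdot\s_3^{-1}\s_2^{-1},\\
v&=\s_4^2\s_3\s_2^2\cdot\s_1\cdot\s_3^{-1}\s_2^2\s_3\cdot\s_4^2\s_3\s_2\s_1^2\s_2^{-1}.
\end{align*}
In $u$ the strand $z$ passes over $H$ and clasps $x$. Then $x$ and $y$ go together around $K$ and around $H$. In $v$ the strand $y$ makes both loops first, before $z$ gets in its way. Counting the crossings (Appendix~\ref{app:table}) gives
\[
\|u\|=\|v\|=40.
\]

\begin{lemma}\label{lem:uv}
The words $u\s_3^2$ and $v$ represent the same braid.
\end{lemma}

\begin{proof}
Put $C=\s_4\s_3^2\s_4$ and $A=\s_2\s_3^2\s_2$. For $\delta=\s_1\s_2\s_3$ we have $\delta\s_1\s_2^2\s_1\delta^{-1}=A$. Hence
\[
u=\s_1\s_2^2\cdot\s_1^{-1}CA\s_1.
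\]
Put $R_0=\s_4^2\s_3\s_2^2$ and $R=\s_1^{-1}R_0\s_1=\s_4^2\s_3\s_2\s_1^2\s_2^{-1}$. By~\eqref{eq:turn},
\[
R_0^2=(\s_4^2\s_3\s_4^2)(\s_2^2\s_3\s_2^2)=CA\s_3^2,
\]
so $u\s_3^2=\s_1\s_2^2R^2$. Next,
\[
\s_2R=\s_4^2\s_3\s_2\s_1^2\s_3\s_2^{-1}=R\,\s_2\s_3\s_2^{-1}=R\,\s_3^{-1}\s_2\s_3.
\]
Therefore $u\s_3^2=\s_1R\cdot\s_3^{-1}\s_2^2\s_3\cdot R=R_0\s_1\cdot\s_3^{-1}\s_2^2\s_3\cdot R=v$.
\end{proof}

\begin{proposition}\label{prop:41}
Every diagram of the braid $u\s_3$ has weighted length at least $41$.
\end{proposition}

\begin{proof}
For this braid
\[
e_{zH}=e_{xy}=1,\qquad e_{xH}=e_{yH}=e_{xK}=e_{yK}=e_{xz}=2,
\]
and $e_{yz}=e_{zK}=e_{HK}=0$. Hence any diagram $D$ of it satisfies $\|D\|=33+2\sum w_pw_qd_{pq}$. Assume that $\|D\|<41$, that is,
\begin{equation}\label{eq:budget}
\sum w_pw_q\,d_{pq}\le3.
\end{equation}

1. Since $w_H=4$, all pairs containing $H$ have defect $0$. Thus $H$ does not cross $K$, it crosses $z$ once, and it crosses each of $x,y$ twice. All these crossings are positive. Let $t_z$ be the moment when $z$ crosses $H$, and let $t_x$, $t_y$ be the moments of the first crossings of $x$, $y$ with $H$. The crossings at $t_x$ and $t_y$ are the only ones where $H$ is the upper strand. The word $u\s_3$ has the same properties.

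2. Erase all strands except $H,x,K$. In the word $u\s_3$ the remaining crossing with $\tau_H=1$ has the homotopy index $m_x^{m_K}\ne m_x$. By Corollary~\ref{cor:single}, in $D$ the strand $x$ crosses $K$ before $t_x$. Since $x<K$ at the moment $t_x$, it does so at least twice. In the same way, $y$ crosses $K$ at least twice before $t_y$.

3. Erase all strands except $z,H,x$. In the word $u\s_3$ the homotopy index is now $m_x^{m_zm_x}$. Let $j$ be the sum of the signs of the crossings of $x$ and $z$ in $D$ before $t_x$. By Corollary~\ref{cor:single} and formula~\eqref{eq:two}, $j\in\{2,3\}$. In particular, the first crossing of $x$ and $z$ happens at a moment $t_1<t_x$. Until $t_x$ we have $H<x$, so
\[
t_z<t_1<t_x.
\]
Just before $t_x$ the strand $x$ is the right neighbour of $H$, and $H<z$. Hence $x<z$ at this moment, so $j$ is odd and $j=3$. Since $e_{xz}=2$, we get $d_{xz}\ge1$. Now~\eqref{eq:budget} shows that $z$ crosses neither $y$ nor $K$, and that
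\begin{equation}\label{eq:rest}
d_{xy}+d_{xK}+d_{yK}\le1.
\end{equation}

4. We have $z<y$ at all times, and $H<z$ after $t_z$. Hence $t_y<t_z$. Just after $t_y$ we have $y<H<x$. At the moment $t_1$ the strands $x$ and $z$ are adjacent, so $x<y$. We also have $x<y$ at the beginning and $y<x$ at the end. Thus $c_{xy}\ge3$, and~\eqref{eq:rest} gives
\[
c_{xy}=3,\qquad c_{xK}=c_{yK}=2.
\]
By step 2, we have $y<K$ after $t_y$. Moreover, there is exactly one interval of time during which $K<x$, and it ends before $t_x$.

5. Erase all strands except $z,x,K$. The word $u\s_3$ gives the braid $\s_1^2\s_2^2\in B_3$. The strand $x$ cannot cross $z$ while $K<x$, because $z<K$ at all times. If this interval preceded $t_1$, then $D$ would give the braid $\s_2^2\s_1^2\ne\s_1^2\s_2^2$. So there is a moment $t_2$, $t_1<t_2<t_x$, at which $y<K<x$.

We have found the following positions of $x$ and $y$, in the order of time.
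\[
\begin{array}{c|c|c|c|c|c}
\text{beginning}&t_y&t_1&t_2&t_x&\text{end}\\ \hline
x<y&y<x&x<y&y<x&x<y&y<x
\end{array}
\]
Hence $c_{xy}\ge5$, which contradicts step 4.
\end{proof}

At the end of $u$ the order of the strands is $H,z,x,y,K$. Hence cabling turns a final letter $\s_3$ into the single letter $\s_7\in B_9$. We arrive at our first result.

\begin{theorem}\label{thm:stallings}
For $n\ge9$ the set of minimal words of $B_n$ is not closed under end extension. Namely, let $W=\Cab(u)$. Then $W\s_7$ is a minimal word of length $41$, whereas the braid $W\s_7\s_7$ has length $40$.
\end{theorem}

\begin{proof}
The word $W\s_7=\Cab(u\s_3)$ has $41$ letters. It is minimal by Propositions~\ref{prop:cable} and~\ref{prop:41} and Remark~\ref{rem:more}. By Lemma~\ref{lem:uv}, the braid $W\s_7^2$ is represented by the word $\Cab(v)$ of length $40$. It has no shorter diagram, because $|W\s_7|=41$.
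\end{proof}

\begin{remark}
Write $i$ for $\s_i$ and $\bar\imath$ for $\s_i^{-1}$. Then
\[
W=2345\;1234\;\;6556\;\;8778\;\;6576\;\;4321\;54322345\;1234\;\;\bar6\bar7\bar5\bar6 .
\]
\end{remark}

\subsection{The language of minimal words}\label{sec:regular}

Now we show that, in a fixed braid group, repeating a fixed word can destroy minimality after an arbitrarily long delay. Consider five strands, in the initial order
\[
y,\ x,\ H,\ z,\ s,\qquad\text{with the weights}\qquad 3,\ 3,\ 28,\ 1,\ 5.
\]
For integers $b\ge1$ and $k\ge0$ let
\begin{equation}\label{eq:g}
g_{b,k}=\s_1^{2b}\cdot\s_2\s_1\cdot\s_3^2\cdot S\cdot\s_2^{-2b}\cdot\s_3^2\cdot\s_2^{2k},
\end{equation}
where
\[
S=\s_4^{-1}\s_3\s_2\s_1^2\s_2^{-1}\s_3^{-1}\s_4^{-1}.
\]
The strands $x$ and $y$ twist three times, and the twists are separated by two clasps of $z$ with $x$. In the subword $S$ the strand $s$ goes around $H$. The nonzero sums of signs are among
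\begin{equation}\label{eq:e}
e_{xH}=e_{yH}=1,\quad e_{sH}=2,\quad e_{sz}=-2,\quad e_{xz}=4,\quad e_{xy}=2k.
\end{equation}
Denote
\[
\varphi_b(k)=\|g_{b,k}\|-24b-18k,
\]
where $\|g_{b,k}\|$ is the weighted length of the braid.

\begin{proposition}\label{prop:upper}
We have $\varphi_b(k)\le530$ for all $k\ge0$, and $\varphi_b(k)\le500$ for $k\ge b$.
\end{proposition}

\begin{proof}
Let $U=\s_3\s_2^2\s_3$. We have $\s_1^{2b}\s_2\s_1=\s_2\s_1\s_2^{2b}$, and $S$ commutes with $\s_2$. Hence, by~\eqref{eq:transfer}, we can cancel the middle twists against the first ones. This gives the diagram
\[
D'=\s_2\s_1\cdot U^{-b}\s_3^2U^b\cdot S\cdot\s_3^2\cdot\s_2^{2k}.
\]

For $k\ge b$ we cancel the middle twists against the last ones instead. Then the crossing of $y$ with $H$ can be postponed, because $\s_1S=S'\s_1$ with $S'=\s_4^{-1}\s_3\s_2^2\s_3^{-1}\s_4^{-1}$. This gives the diagram
\[
D''=\s_1^{2b}\cdot\s_2\cdot\s_3^2\cdot S'\cdot\s_1\cdot U^b\s_3^2U^{-b}\cdot\s_2^{2(k-b)},
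\]
in which $y$ does not cross $s$. By Appendix~\ref{app:table}, $\|D'\|=24b+18k+530$ and $\|D''\|=24b+18k+500$.
\end{proof}

The next lemma shows that this saving is possible only if the first twists are kept in the diagram.

\begin{lemma}\label{lem:gate}
Let $D$ be a diagram of $g_{b,k}$ in which all pairs containing $H$ have defect $0$. Then either $c_{xs}\ge2$ and $c_{ys}\ge2$, or $D$ has at least $2b$ positive crossings between $x$ and $y$.
\end{lemma}

\begin{proof}
By~\eqref{eq:e}, the strand $H$ does not cross $z$, it crosses each of $x,y$ once, and it crosses $s$ twice. All these crossings are positive. The only one where $H$ is the upper strand is the first crossing with $s$. Let $t_0$ be its moment. The word~\eqref{eq:g} has the same properties. We compute the homotopy index in that word and apply Corollary~\ref{cor:single}. It follows that, in $D$ with $H$ erased, the label of $s$ at the moment $t_0$ is
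\begin{equation}\label{eq:label}
Zm_sZ^{-1},\qquad\text{where}\quad Z=m_z^{Xm_z},\quad X=m_x^{(m_ym_x)^b}.
\end{equation}

Suppose that both $x$ and $y$ cross $H$ before $t_0$. Just after $t_0$ the strand $s$ is to the left of both of them, while at the beginning and at the end it is to the right of both. So the first alternative holds.

Suppose that at most one of $x,y$ crosses $H$ before $t_0$. If neither does, put $P=1$. If one does, let $P$ be its label at the moment when it crosses $H$. Up to that moment $x$ and $y$ have crossed only each other, so $P\in\langle m_x,m_y\rangle$. In both cases the labels of all strands to the right of $H$ lie in the subgroup $\langle P,m_z,m_s\rangle$ until $t_0$.

Consider normal forms in the free product $\langle m_x,m_y\rangle*\langle m_z,m_s\rangle$. For an element of $\langle P,m_z,m_s\rangle$, every syllable from the first factor is a power of $P$. The element~\eqref{eq:label} has the normal form
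\[
m_z^{-1}\cdot X^{-1}\cdot m_z\cdot X\cdot(m_zm_sm_z^{-1})\cdot X^{-1}\cdot m_z^{-1}\cdot X\cdot m_z.
\]
Hence $X$ is a power of $P$. The element $P$ is trivial or conjugate to $m_x$ or $m_y$. Abelianization shows that $P=X$, and that the strand which has crossed $H$ is $x$. By~\eqref{eq:two}, the sum $j$ of the signs of the earlier crossings of $x$ and $y$ satisfies $\lfloor j/2\rfloor=b$. So the second alternative holds.
\end{proof}

\begin{proposition}\label{prop:lower}
If $0\le k\le b-5$ then $\varphi_b(k)\ge502$.
\end{proposition}

\begin{proof}
Let $D$ be a diagram of $g_{b,k}$, and let $\nu$ be the number of negative crossings between $x$ and $y$ in $D$. Then there are $2k+\nu$ positive ones, and $c_{xy}=2k+2\nu$.

Erasing $H$ and $s$ gives a diagram of the braid $\s_1^{2b}\s_2^2\s_1^{-2b}\s_2^2\s_1^{2k}$ on the strands $y,x,z$. By Lemma~\ref{lem:three} in Appendix~\ref{app:three}, $c_{xz}+c_{yz}\ge8b-4\nu-4$. So the three pairs among $x,y,z$ contribute to $\|D\|$ at least
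\[
9(2k+2\nu)+3(8b-4\nu-4)=24b+18k+6\nu-12.
\]
By~\eqref{eq:e}, the pair $\{s,z\}$ contributes at least $10$. The pairs containing $H$ contribute $448+56\sum_p w_pd_{pH}$. Adding the two remaining pairs, we get
\[
\|D\|-24b-18k\ \ge\ 446+6\nu+15(c_{xs}+c_{ys})+56\sum_pw_pd_{pH}.
\]

If some $d_{pH}$ is positive, the right side is at least $502$. Otherwise Lemma~\ref{lem:gate} applies. In its first alternative $15(c_{xs}+c_{ys})\ge60$. In the second one $2k+\nu\ge2b$, so $6\nu\ge12(b-k)\ge60$. In both cases the right side is at least $506$.
\end{proof}

Propositions~\ref{prop:upper} and~\ref{prop:lower} lead to our second result.

\begin{theorem}\label{thm:regular}
For $n\ge40$ the minimal words of $B_n$ in the Artin generators do not form a regular language.
\end{theorem}

\begin{proof}
By Remark~\ref{rem:more}, the minimal words of $B_{40}$ are exactly the minimal words of $B_n$ which use only the letters $\s_1^{\pm1},\dots,\s_{39}^{\pm1}$. Restriction to a smaller alphabet preserves regularity, so we can take $n=40$.

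Assume that the language is accepted by a deterministic automaton with $N$ states. Fix $b=29N+5$, and write $\varphi=\varphi_b$ and $G_k=\Cab(g_{b,k})\in B_{40}$. By Proposition~\ref{prop:cable},
\[
|G_k|=24b+18k+\varphi(k).
\]
We have $G_{k+1}=G_kT$, where $T$ is the cable of the last two letters $\s_2^2$. The word $T$ has length $18$ and does not depend on $k$. Hence $\varphi$ is non-increasing.

By Propositions~\ref{prop:upper} and~\ref{prop:lower}, the thirty integers $\varphi(0),\varphi(N),\dots,\varphi(29N)$ lie in the interval $[502,530]$, which contains only $29$ integers. So $\varphi$ is constant on some interval $[k_0,k_0+N]$, and $\varphi(k_0)\ge502$.

Let $V$ be a minimal word for $G_{k_0}$. Then the words $VT^i$, $0\le i\le N$, are minimal. Two of them, say $VT^i$ and $VT^{i'}$ with $i<i'$, bring the automaton to the same state. Hence the words $VT^{i+r(i'-i)}$ are accepted for all $r\ge0$, and so they are minimal. This means that $\varphi(k)=\varphi(k_0)\ge502$ for arbitrarily large $k$, which contradicts Proposition~\ref{prop:upper}.
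\end{proof}

The \emph{cone type} of a braid $\beta$ is the set of words $V$ such that $|\beta V|$ equals $|\beta|$ plus the length of $V$. If there are finitely many cone types, they are the states of an automaton which accepts the minimal words. The falsification by fellow traveller property also implies that the minimal words form a regular language~\cite{NS}.

\begin{corollary}
For $n\ge40$ the group $B_n$ with the Artin generators has infinitely many cone types and does not have the falsification by fellow traveller property.
\end{corollary}

\begin{remark}
R.~Charney and L.~Paris~\cite{CP} proved that a minimal word for an element of a standard parabolic subgroup of an Artin group uses only the generators of this subgroup. Hence Theorem~\ref{thm:stallings} extends to every Artin group with a standard parabolic subgroup of type $A_8$. Similarly, Theorem~\ref{thm:regular} extends to every Artin group with one of type $A_{39}$.
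\end{remark}

\section{Open questions}\label{sec:open}

Our examples leave several problems unresolved.
\begin{enumerate}
\item Does end extension preserve minimality in $B_n$ for $4\le n\le8$?
\item What is the smallest $n$ for which the minimal words do not form a regular language? It lies between $4$ and $40$, and we have not tried to optimize the weights.
\item Is there a regular language which contains one minimal word for each element of $B_n$ and no other words? Theorem~\ref{thm:regular} concerns the set of all minimal words and does not exclude this.
\item Is the growth series of $B_n$ in the Artin generators rational for $n\ge4$?
\end{enumerate}

\appendix

\section{Diagrams on three strands}\label{app:three}

The estimate below is a version, for labelled strands, of the exchange between one letter and two letters of the opposite sign which underlies~\cite{Berger,Sabalka}.

\begin{lemma}\label{lem:three}
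Let $D$ be a diagram of the braid
\begin{equation}\label{eq:three}
\s_1^{2b}\s_2^2\s_1^{-2b}\s_2^2\s_1^{2k},\qquad b\ge1,\ k\ge0,
\end{equation}
on strands with the initial order $y,x,z$. If $D$ has $\nu$ negative crossings between $x$ and $y$, then $c_{xz}+c_{yz}\ge8b-4\nu-4$.
\end{lemma}

\begin{proof}
Let $\Delta=\s_1\s_2\s_1$ and $\rho=\s_1\s_2$. Then $B_3=\langle\Delta,\rho\mid\Delta^2=\rho^3\rangle$. The Bass--Serre tree of this amalgam has the vertices $g\langle\Delta\rangle$ of valence $2$ and the vertices $g\langle\rho\rangle$ of valence $3$.

Let $\Theta$ be the directed graph with the vertices $g\langle\Delta\rangle$ and the edges $g\langle\Delta\rangle\to g\s_i\langle\Delta\rangle$, $i=1,2$. We have $\s_1=\rho^{-1}\Delta$ and $\s_2=\Delta\s_1\Delta^{-1}$. Hence $\Theta$ is obtained from the tree by replacing each vertex of valence $3$ with a directed triangle on its three neighbours. In particular, the triangles have no common edges, and they form a basis of the group of $1$-cycles of $\Theta$.

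A diagram defines a path in $\Theta$ which starts at $\langle\Delta\rangle$. A positive letter follows an edge, and a negative letter goes against an edge. The edge determines the pair of strands which cross, because $\Delta$ reverses the order of the strands and conjugates $\s_1$ to $\s_2$. The word $\s_1\s_2\s_1$ goes once around a triangle. So the three sides of a triangle correspond to the three pairs of strands.

Two consecutive letters of a reduced word lie in the same triangle exactly when they have the same sign and different indices. In the word~\eqref{eq:three} no three consecutive letters lie in one triangle. So its path leaves each triangle through a vertex other than the one where it entered. Since the triangles are arranged in a tree, the path never returns to a triangle. The $2b$ letters $\s_1^{-1}$ therefore lie in $2b$ different triangles, and no other letter of~\eqref{eq:three} lies in these triangles.

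The path of $D$ has the same ends, so as a $1$-chain it differs from the path of~\eqref{eq:three} by a cycle. In each of our $2b$ triangles its coefficients on the sides $\{x,y\}$, $\{x,z\}$, $\{y,z\}$ are $r-1$, $r$, $r$, for an integer $r$ depending on the triangle. If $r\le0$, then $D$ has a negative crossing of $x$ and $y$ in this triangle. This happens for at most $\nu$ triangles. If $r\ge1$, then $D$ has at least two positive crossings involving $z$ in this triangle.

Hence $z$ has at least $2(2b-\nu)$ positive crossings. The sum of the signs of its crossings is $4$, so $c_{xz}+c_{yz}\ge4(2b-\nu)-4$.
\end{proof}

\section{Tables of crossings}\label{app:table}

The columns headed by a diagram give the numbers $c_{pq}$. Pairs which are not listed do not cross in these diagrams.

The diagrams of Section~\ref{sec:stallings}:
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
pair & $w_pw_q$ & $u$ & $v$\\ \hline
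$z,H$ & 8 & 1 & 1\\
$x,H$ & 4 & 2 & 2\\
$y,H$ & 4 & 2 & 2\\
$x,z$ & 2 & 4 & 4\\
$y,z$ & 2 & 2 & 0\\
$x,K$ & 1 & 2 & 2\\
$y,K$ & 1 & 2 & 2\\
$x,y$ & 1 & 0 & 4\\ \hline
\multicolumn{2}{|c|}{weighted length} & 40 & 40\\ \hline
\end{tabular}
\end{center}

The diagrams of Section~\ref{sec:regular}:
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
pair & $w_pw_q$ & $D'$ & $D''$ (for $k\ge b$)\\ \hline
$x,H$ & 84 & 1 & 1\\
$y,H$ & 84 & 1 & 1\\
$s,H$ & 140 & 2 & 2\\
$s,z$ & 5 & 2 & 2\\
$x,s$ & 15 & 2 & 2\\
$y,s$ & 15 & 2 & 0\\
$x,z$ & 3 & $4b+4$ & $4b+4$\\
$y,z$ & 3 & $4b$ & $4b$\\
$x,y$ & 9 & $2k$ & $2k$\\ \hline
\multicolumn{2}{|c|}{weighted length} & $24b+18k+530$ & $24b+18k+500$\\ \hline
\end{tabular}
\end{center}

\end{document}
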